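# PatientSVD: Instance-Optimal $k$-SVD From a Single Random Vector

Claude

*Autonomous unpublished manuscript*

**Abstract**

The LazySVD theorem of Allen-Zhu and Li computes the top $k$ singular vectors of a matrix, to multiplicative error $\delta$, with $\widetilde O(k/\sqrt\delta)$ matrix-vector products. This count is essentially optimal in the worst case, but it can be far from optimal on a given matrix.

We give an algorithm with the same guarantees whose cost is optimal spectrum by spectrum. It uses $\widetilde O(\mathsf{OPT}+k)$ products, where $\mathsf{OPT}$ is the cost of the best adaptive randomized algorithm that knows all the singular values in advance. The logarithms involve the spacing of the top $k$ singular values, and a tiny random perturbation handles ties. Over $\mathbb C$ the comparison is with the same spectrum. Over $\mathbb R$ it is with the spectrum in which every singular value appears twice.

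The main tool is a polynomial method for matrix-vector algorithms. If one singular value is deleted from a randomly rotated matrix, the acceptance probability of any $q$-query algorithm is a polynomial of degree $2q$ in the square of the deleted value.

## 1 Introduction

The $k$-SVD problem asks for the $k$ leading left singular vectors of a $d\times n$ matrix $A$. These are the leading eigenvectors of $M=AA^*$, whose eigenvalues we denote by $\lambda_1\ge\dots\ge\lambda_d$.

The main theorem of Allen-Zhu and Li [1, Theorems 4.1 and 4.2] finds $k$ orthonormal vectors that are almost orthogonal to every eigenvector below $(1-\delta)\lambda_k$. The vectors also satisfy spectral, Schatten and Rayleigh quotient guarantees. The algorithm uses $\widetilde O(k/\sqrt\delta)$ products, as block Krylov iteration does [2], and each product costs $O(\mathsf{nnz}(A)+kd)$ time.

Three lines of work bear on whether this can be improved.

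The *first line* gives **worst-case lower bounds** [3, 4, 5, 6]. They show that the rate $k/\sqrt\delta$ is essentially optimal over all matrices. The proofs use specially chosen ensembles, so they say little about any other spectrum.

The *second line* gives **spectrum-dependent upper bounds**. The closest to our work is by Meyer, Musco and Musco [7]. They show that a Krylov method with one starting vector matches the known bound for every block size $\ell\ge k$, up to logarithms in the eigenvalue spacing. This leaves open whether some other algorithm does much better.

The *third line* gives **reductions to Krylov methods**. Nemirovski [8] proved that Krylov information is optimal for deterministic linear solvers. For randomized algorithms, Chewi et al. [9] simulate $q$ adaptive queries by a block Krylov method, at a cost of order $q^2$ queries and under the condition $q^2<d$.

| Paper | Number of products | Matching lower bound |
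|---|---|---|
| block Krylov [2], LazySVD [1] | $\widetilde O(k/\sqrt\delta)$ | worst case |
| single-vector Krylov [7] | the above, or $\widetilde O\big(\ell/\sqrt{1-\lambda_{\ell+1}/\lambda_k}\big)$ for any $\ell\ge k$ | worst case |
| **Corollary 4.5** | $\widetilde O\big(\sum_{i\le k}(\delta+1-\lambda_k/\lambda_i)^{-1/2}\big)$ | worst case |
| **Corollaries 4.3 and 4.4** | $\widetilde O(\mathsf{OPT}+k)$ | each spectrum |

Table 1: Comparison among matrix-vector methods. The last row assumes that $\lambda_1,\dots,\lambda_k$ are distinct, and its logarithms involve their spacing.

### 1.1 Our Results and the Questions They Leave

We determine the cost of $k$-SVD on an individual spectrum, up to logarithmic factors and an additive $k$. It is the least degree of a polynomial that vanishes at $\lambda_1,\dots,\lambda_k$, equals $1$ at a point slightly below $\lambda_k$, and is bounded at the eigenvalues below that point.

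- **Gap-dependent $k$-SVD.** The plain Lanczos method is within one logarithmic factor of every algorithm, including algorithms designed for the given spectrum (Corollary 4.3).
- **Gap-free $k$-SVD.** Our algorithm `PatientSVD` decides for itself when to stop and delivers all the guarantees of LazySVD. It is within two logarithmic factors of every algorithm that delivers just the first guarantee (Corollary 4.4).
- **An explicit improvement.** On every matrix, the factor $k/\sqrt\delta$ in the LazySVD running time can be replaced by the sum in Table 1 (Corollary 4.5).

The sum never exceeds $k/\sqrt\delta$. If the top $k$ eigenvalues are evenly spaced in $[\lambda_k,2\lambda_k]$, it is $O(k+1/\sqrt\delta)$ whatever the other eigenvalues are. The earlier bounds in Table 1 remain of order $k/\sqrt\delta$ on such a matrix when many eigenvalues lie just below $\lambda_k$.

To our knowledge, instance optimality against adaptive randomized algorithms was not known even for $k=1$. In that case we need no spacing assumption.

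Our results have the following limits.

- For real competitors we must double the multiplicities (Remark 4.6).
- For ties among the top $k$ eigenvalues, we compare with the hardest spectrum within an inverse-polynomial distance.
- The gap-free comparison is made at inverse-polynomial accuracy in guarantee (a) of Theorem 4.1. A spectral norm guarantee alone may be cheaper.
- We work in exact arithmetic and do not improve the stochastic bound of [1].

We do not know whether the first two limits can be removed.

**Other Related Work.** Jambulapati et al. [10] sharpen the deflation analysis of [1], and Kacham and Woodruff [11] prove its numerical stability. Our notion of optimality follows [12, 13], and the polynomial method originates in query complexity [14]. Theorem 3.2 is a matrix analogue of the knot-removal identity for simplex splines [15]. Interpolating at the top eigenvalues and breaking ties by a random diagonal perturbation both follow [7]. Our Test 2 adapts the probabilistic eigenvalue bounds of [16].

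## 2 Preliminaries

Let $1\le k<d\le n$, appending zero columns to $A$ if needed. Assume $0\preceq M\preceq I$, and let $u_1,\dots,u_d$ be the eigenvectors of $M$. The norm $\|\cdot\|$ is the Euclidean or spectral norm. For orthonormal $V=(v_1,\dots,v_k)$, let $V_j$ be its first $j$ columns and put $M_j=(I-V_jV_j^*)M(I-V_jV_j^*)$.

A *query* submits vectors $x,y$ and receives $Ax$ and $A^*y$. Algorithms may be adaptive and randomized, and their steps may be arbitrary Borel maps. A *random rotation with spectrum $\lambda$* is $R_1\Sigma R_2^*$, where $\Sigma$ is the $d\times n$ diagonal matrix with entries $\sqrt{\lambda_i}$ and $R_1,R_2$ are independent Haar unitaries.

**Definition 2.1** (benchmark). *$\mathsf{OPT}(\lambda,k,\delta,\varepsilon)$ is the least $q$ for which some $q$-query algorithm, given a random rotation with spectrum $\lambda$, outputs with probability at least $2/3$ an orthonormal $d\times k$ matrix $V$ with $\|U^*V\|\le\varepsilon$. Here $U$ holds the eigenvectors with eigenvalue at most $(1-\delta)\lambda_k$. The algorithm may depend on $\lambda,k,\delta,\varepsilon$.*

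Let $\mathcal K_m=\mathrm{span}\{g,Mg,\dots,M^{m-1}g\}$. The *Ritz pairs* $(\vartheta_i,y_i)$ are the eigenpairs of the compression of $M$ to $\mathcal K_m$, in decreasing order, and $\chi(x)=\prod_i(x-\vartheta_i)$. We use three standard facts:

- $\vartheta_i\le\lambda_i$;
- $\chi(M)g\perp\mathcal K_m$;
- $\chi(M)g=0$ if $\dim\mathcal K_m<m$.

As in [2], we treat eigenproblems of compressed matrices as exactly solvable at their usual cost. We also use two published results.

**Lemma 2.2** (gap-free Wedin theorem, [1, Lemma B.3]). *Let $M,M'$ be PSD with $\|M-M'\|\le\sigma$. If $U$ holds eigenvectors of $M$ with eigenvalue at most $\mu$, and $U'$ holds eigenvectors of $M'$ with eigenvalue at least $\mu+\tau$, then $\|U^*U'\|\le\sigma/\tau$.*

The proof in [1] also works over $\mathbb C$.

**Lemma 2.3** (Minami's estimate [17, 18]). *Add independent uniform variables in $[0,\sigma]$ to the diagonal of a fixed Hermitian $d\times d$ matrix. A fixed interval $J$ then contains two or more eigenvalues with probability $O((d|J|/\sigma)^2)$.*

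## 3 A Specific Approximation Problem: The Polynomial Method

**Definition 3.1** (separating degree). *Let $\lambda_1,\dots,\lambda_k$ be distinct and let $0\le\theta<\lambda_k$. Then $\deg_\theta$ is the least degree of a real polynomial $a$ such that*
$$a(\lambda_1)=\dots=a(\lambda_k)=0,\qquad a(\theta)=1,\qquad |a(\lambda_j)|\le 8/5\ \text{ whenever }\lambda_j\le\theta .$$

The next theorem extracts such polynomials from arbitrary algorithms.

**Theorem 3.2** (polynomial method). *Fix $\mu_0,\dots,\mu_d\ge0$, and let $\nu_i$ be the law of a random rotation with spectrum $(\mu_j)_{j\ne i}$. For every $q$-query algorithm with output in $[0,1]$, there is a real polynomial $a$ of degree at most $2q$ such that the expected output under $\nu_i$ equals $a(\mu_i)$ for all $i$.*

The theorem places no condition on the dimension or on the multiplicities. It gives the following bound.

**Theorem 3.3** (lower bound). *Let $\lambda_1>\dots>\lambda_k>0$, $\delta\in(0,1/4]$ and $0<\varepsilon\le\delta\lambda_k/(10d)^3$. Then some $\theta\in[(1-2\delta)\lambda_k,\lambda_k)$ satisfies*
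$$\deg_\theta\le2\,\mathsf{OPT}(\lambda,k,\delta,\varepsilon)+4k .$$

Both theorems are proved in Appendix A.

## 4 Main Algorithm and Theorems

`PatientSVD` grows one Krylov space until three tests certify an answer.

**Algorithm 1** `PatientSVD`$(M,k,\delta,\varepsilon,\eta,p)$

Set $\zeta=\varepsilon\eta/(100k)$, $s=\lceil\log_2(4/\zeta)\rceil$ and $w=p/(k\sqrt d)$. Draw a uniformly random unit vector $g$. For $m=k,2k,4k,\dots$, do the following.

1. Compute the Ritz pairs of $\mathcal K_m$. Put $c=\vartheta_k$, $\rho=\delta c/4$ and $b=c+\rho/4$. Let $h<k$ be the number of Ritz values above $b$, and let $Y=(y_1,\dots,y_h)$.
2. **Test 1:** $\|My_i-\vartheta_iy_i\|\le\zeta$ for all $i\le h$.
3. **Test 2:** $w|\chi(z)|>\|\chi(M)g\|$ for every $z\ge b+\zeta$ at distance at least $\zeta$ from $\vartheta_1,\dots,\vartheta_h$.
4. Let $\pi(x)=((x-c)/\rho)^s$. Choose an orthonormal $d\times(k-h)$ matrix $Z$, with columns in $\mathcal K_m\cap Y^\perp$, that minimizes $\|\pi(M)Z\|$.
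5. **Test 3:** $\|\pi(M)Z\|\le\zeta$.
6. If all three tests pass, return $V=(Y,Z)$.

### 4.1 Our Core Theorems

Both theorems hold over $\mathbb R$ and over $\mathbb C$. They assume
$$\delta,\eta,p\in(0,1/4],\qquad0<\varepsilon\le\delta\lambda_k/8,\qquad\lambda_i-\lambda_{i+1}\ge\eta\ \text{ for all }i<k. \tag{4.1}$$
Write $L=\log(d/(\varepsilon\eta p))$.

**Theorem 4.1** (approximation). *With probability at least $1-p$, `PatientSVD` returns an orthonormal $V$ with the following properties.*

*(a) Core guarantee: $\|U^*V\|\le\varepsilon$, where $U$ holds the eigenvectors with eigenvalue at most $(1-\delta)\|M_{k-1}\|$.*

*(b) Residual guarantee: $\lambda_j(M_k)\le(1+\delta)\lambda_{k+j}+\varepsilon$ for all $j\le d-k$.*

*(c) Rayleigh quotient guarantee: $|v_i^*Mv_i-\lambda_i|\le\delta\lambda_k$ for all $i\le k$.*

If $\varepsilon\le\delta\lambda_{k+1}/d$, part (b) shows that every Schatten norm of $M_k$, including the spectral norm, is within a factor $1+2\delta$ of optimal. After halving $\delta$, we therefore obtain all four conclusions of [1, Theorem 4.1]. Since $\|M_{k-1}\|\ge\lambda_k$, part (a) implies the requirement of Definition 2.1.

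**Theorem 4.2** (running time). *On the same event, for every $\theta\in[(1-4\delta)\lambda_k,\lambda_k)$, `PatientSVD` uses $O(L^2\deg_\theta)$ products with $M$. Its running time is*
$$\widetilde O\big(\deg_\theta\cdot(\mathsf{nnz}(A)+kd)\big).$$
*If $M$ is given explicitly, $\mathsf{nnz}(M)$ replaces $\mathsf{nnz}(A)$.*

### 4.2 Our Main Results for $k$-SVD

**Corollary 4.3** (Gap-dependent $k$-SVD). *Let $\eta=\min_{i\le k}(\lambda_i-\lambda_{i+1})>0$. Suppose some $q$-query algorithm, given a random rotation with spectrum $\lambda$, finds with probability at least $2/3$ an orthonormal $d\times k$ matrix $V$ with $V^*MV\succ\lambda_{k+1}I$.*

*Then for every $M$ with this spectrum and all $\varepsilon,p\in(0,1/4]$, after $m=O((q+k)L)$ Lanczos steps, the top $k$ Ritz vectors satisfy, with probability at least $1-p$,*
$$\|(u_{k+1},\dots,u_d)^*(y_1,\dots,y_k)\|\le\varepsilon .$$

**Corollary 4.4** (Gap-free $k$-SVD). *Assume (4.1) and $\varepsilon\le\delta\lambda_k/(10d)^3$. With probability at least $1-p$, `PatientSVD` achieves (a)–(c) using*
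$$O\big((\mathsf{OPT}(\lambda,k,\delta,\varepsilon)+k)\,L^2\big)\ \text{ products.}$$

**Corollary 4.5** (arbitrary matrices). *Let $0\preceq M\preceq I$ be arbitrary. Let $\delta,p\in(0,1/4]$, $0<\varepsilon\le\delta\lambda_k/(20d)^3$ and $0<\sigma\le\varepsilon^2/8$. Run `PatientSVD` with parameters $\delta/2$, $\varepsilon/4$ and $\eta=\Theta(p\sigma^2/d^2)$ on*
$$M'=(1-\sigma)M+\sigma\,\mathrm{diag}(t_1,\dots,t_d),$$
*where the $t_i$ are independent and uniform in $[0,1]$.*

*With probability at least $1-2p$, the output satisfies (a)–(c) for $M$. The number of products is at most each of*
$$\widetilde O\Big(k+\sup_{\|\lambda'-\lambda\|_\infty\le\sigma}\mathsf{OPT}(\lambda',k,\delta,\varepsilon)\Big)\qquad\text{and}\qquad\widetilde O\Big(\sum_{i=1}^k\frac1{\sqrt{\delta+1-\lambda_k/\lambda_i}}\Big).$$
*The time per product is $\widetilde O(\mathsf{nnz}(A)+kd)$. Here $\widetilde O$ hides powers of $\log(d/(\sigma p))$.*

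**Remark 4.6** (real competitors). Define $\mathsf{OPT}_{\mathbb R}$ using real matrices and orthogonal rotations, and let $\lambda^{(2)}$ list each eigenvalue twice. Then
$$\mathsf{OPT}(\lambda,k,\delta,\sqrt2\varepsilon)\le\mathsf{OPT}_{\mathbb R}(\lambda^{(2)},2k,\delta,\varepsilon).$$
So our cost on a real matrix $A$ is, up to logarithms and an additive $k$, at most the optimal real cost on rotations of $A\oplus A$.

To prove the inequality, view a complex input as a real $2d\times2n$ matrix, rotate it randomly, and run the real algorithm. Its output is a matrix $V\in\mathbb C^{d\times2k}$ with $\|U^*V\|\le\sqrt2\varepsilon$ and $V^*V=I+\mathrm iN$, where $N$ is real antisymmetric. The spectrum of $V^*V$ is symmetric about $1$, so $V$ has $k$ singular values that are at least $1$. Return the corresponding left singular vectors.

### 4.3 High-Level Ideas Behind Our Theorems

We describe the case with a gap, taking $\theta=\lambda_{k+1}$.

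**Obtain a Polynomial.** Add a second copy of $\theta$ to the spectrum, and then delete one entry. Run the competitor, and accept if its output certifies $k$ eigenvalues above $\theta$. By Theorem 3.2, the acceptance probability is a polynomial in the deleted entry.

- At $\theta$ it is at least $2/3$, because we are back at the original spectrum.
- At $\lambda_1,\dots,\lambda_k$ it is zero, because only $k-1$ eigenvalues remain above $\theta$.
- At all other eigenvalues it lies in $[0,1]$.

**Obtain an Algorithm.** Reflect the roots to the right of $\theta$ across $\theta$. This does not increase the polynomial on the lower eigenvalues. It does make the polynomial grow beyond $\theta$, by a factor of at least $2^{k-i+1}$ at $\lambda_i$. A logarithmic power of this growth pays for isolating $u_i$ from the other top eigenvectors. Hence $\mathcal K_m$ approximately contains each $u_i$.

**Remove the Gap.** Without a gap, the competitor may choose among many acceptable eigenvectors, and deleting one need not make it fail. We therefore hide only a $k$-subset of these eigenvectors. We then add the resulting polynomials over all subsets, weighted by squared minors of the output. The Cauchy–Binet formula keeps this sum bounded.

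# Appendix

## A Proof Details for Section 3

### A.1 Proof of Theorem 3.2

**Lemma A.1.** *Fix a deterministic $q$-query algorithm, a finite measure on inputs, and $\tau>0$. There is a $q$-query algorithm whose queries and output are continuous functions of the previous answers, and which has the same run outside a set of measure $\tau$. An output in $[0,1]$ can be kept in $[0,1]$.*

*Proof.* Apply Lusin's theorem to each of the $q+1$ maps, with respect to the law of its argument under the original algorithm. Extend each restriction by Tietze's theorem, and take a union bound. □

*Proof of Theorem 3.2.* Let $c_0,\dots,c_d$ be real numbers with $\sum_ic_i\mu_i^t=0$ for $0\le t\le2q$, and put $\nu=\sum_ic_i\nu_i$. Let $F(A)$ be the output on input $A$. By linear duality, it suffices to prove $\int F\,d\nu=0$ for every such $c$. By averaging, we may assume that the algorithm is deterministic. We use the real inner product $\mathrm{Re}\,\mathrm{tr}(N^*A)$ on matrices.

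*Step 1: the Fourier transform $\widehat\nu$ vanishes at every $N$ of rank $r\le2q$.* Let $W$ be an orthonormal basis of the range of $N$. The inner product of $N$ and $A$ depends only on $W^*A$. Given $R_1$, the law of $W^*A$ depends only on its Gram matrix $T=W^*MW$, because $R_2$ is Haar. Thus $\widehat\nu_i(N)$ is the expectation of a bounded function of $T$, and this function does not depend on $i$.

Let $\xi_j$ be independent standard complex Gaussians in $\mathbb C^r$. Under $\nu_i$, the matrix $T$ has the law of $S_0^{-1/2}S_1S_0^{-1/2}$, where
$$S_0=\sum_{j\ne i}\xi_j\xi_j^*,\qquad S_1=\sum_{j\ne i}\mu_j\xi_j\xi_j^* .$$
At Hermitian matrices $(B_0,B_1)$, the characteristic function of $(S_0,S_1)$ is
$$\prod_{j\ne i}\det(I-\mathrm iB_0-\mathrm i\mu_jB_1)^{-1}=\det(I-\mathrm iB_0-\mathrm i\mu_iB_1)\prod_{j=0}^d\det(I-\mathrm iB_0-\mathrm i\mu_jB_1)^{-1}.$$
The last product does not depend on $i$. The determinant in front of it is a polynomial of degree at most $r$ in $\mu_i$. So the laws of $(S_0,S_1)$, summed with weights $c_i$, cancel. Hence $\widehat\nu(N)=0$.

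*Step 2: a smoothed version of $\nu$ annihilates every algorithm.* Convolve $\nu$ with an isotropic Gaussian of variance $\sigma^2$. The result has a Schwartz density $\varphi_\sigma$, and $\widehat\varphi_\sigma$ also vanishes at all matrices of rank at most $2q$.

The inputs consistent with a complete transcript form an affine subspace. The orthogonal complement of its direction consists of the matrices $\sum_{t\le q}(z_tx_t^*+y_tz_t'^*)$, where $(x_t,y_t)$ are the queries and $z_t,z_t'$ are arbitrary. All of these have rank at most $2q$. By the Fourier slice theorem, $\varphi_\sigma$ integrates to zero over the affine subspace. So does $F\varphi_\sigma$, since $F$ is constant there.

Now induct backwards on the length of the transcript. On the affine subspace of a partial transcript, the next query is fixed. The possible answers split this subspace into parallel affine subspaces, and on each of them the integral is zero. By Fubini's theorem, the integral over the larger subspace is zero too. The empty transcript gives $\int F\varphi_\sigma=0$.

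*Step 3: remove the smoothing.* If $F$ is continuous, letting $\sigma\to0$ gives $\int F\,d\nu=0$. For a general algorithm, apply Lemma A.1 with the measure $\sum_i\nu_i$ and let $\tau\to0$. □

### A.2 Proof of Theorem 3.3

Let $\mathcal A$ be an optimal competitor, making $q$ queries, and fix its best random seed. Put $\gamma=\delta\lambda_k/(3d)$. By pigeonhole, $[(1-2\delta)\lambda_k,(1-\delta)\lambda_k]$ contains an interval $(\theta,\theta+3\gamma)$ free of eigenvalues. Let $\ell\ge k$ be the number of eigenvalues above $\theta$.

**Breaking ties.** Apply Lemma A.1 to $\mathcal A$ and orthonormalize the new output by its polar factor. The output is then continuous near every input on which the run is unchanged.

We may therefore lower $\lambda_{k+1},\dots,\lambda_\ell$ slightly, so that $\lambda_1>\dots>\lambda_\ell\ge\theta+2\gamma$, while keeping
$$\Pr\big[\|\Pi_0V\|\le2\varepsilon\big]\ge0.66 .$$
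Here $\Pi_0$ projects onto the eigenvalues at most $\theta$. This change does not affect $\deg_\theta$.

**One test for each subset.** For each $k$-subset $S\subseteq[\ell]$, define an algorithm on inputs $B$ of size $(d-\ell+k)\times(n-\ell+k)$. It draws Haar unitaries $R_1,R_2$ and runs $\mathcal A$ on
$$A=R_1\Big(B\oplus\mathrm{diag}(\sqrt{\lambda_j})_{j\in[\ell]\setminus S}\Big)R_2^*,$$
obtaining $V$. Let $X$ be the first $d-\ell+k$ rows of $R_1^*V$, and let $H=BB^*$.

If $X$ has rank $k$, the algorithm takes an orthonormal basis $Z$ of its range and computes $HZ$ with $2k$ more queries. It outputs $f_S=\det(X^*X)$ if
$$Z^*HZ\succeq(\theta+\gamma)I\qquad\text{and}\qquad\|(I-ZZ^*)HZ\|\le\alpha:=\frac\gamma{10\sqrt k}. \tag{A.1}$$
In every other case it outputs $f_S=0$.

Apply Theorem 3.2 to the list consisting of $\theta$, the $\lambda_j$ with $j\in S$, and the $\lambda_j$ with $j>\ell$. We obtain a polynomial $a_S$ of degree at most $2q+4k$. We evaluate it at three kinds of points.

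**(i) If $j\in S$, then $a_S(\lambda_j)=0$.** With $\lambda_j$ deleted, $H$ has only $k-1$ eigenvalues above $\theta$. So (A.1) fails.

In the other two cases, $A$ is a random rotation whose spectrum does not depend on $S$, and whose top $\ell$ eigenvalues are $\lambda_1,\dots,\lambda_\ell$. Let $\Pi_S$ project onto $\{u_j\}_{j\in S}$. Up to an isometry, $X=(\Pi_S+\Pi_0)V$. So all the $f_S$ can be evaluated on one common pair $(A,V)$. Let $V_S$ be the $k\times k$ matrix with rows $u_j^*V$ for $j\in S$, and put $\omega_S=|\det V_S|^2$.

**(ii) If $j>\ell$, then $\sum_Sa_S(\lambda_j)\le1/0.99$.** Suppose (A.1) holds. Applying $\Pi_0$ to $HZ-Z(Z^*HZ)$ gives
$$(\theta+\gamma)\|\Pi_0Z\|\le\theta\|\Pi_0Z\|+\alpha .$$
Thus $\|\Pi_0Z\|\le\alpha/\gamma$, and
$$\omega_S=\det(X^*X)\det(Z^*\Pi_SZ)\ge f_S\Big(1-\frac1{100k}\Big)^k\ge0.99f_S .$$
The claim follows because $\sum_S\omega_S\le1$ by Cauchy–Binet.

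**(iii) $\sum_Sa_S(\theta)\ge0.66\cdot0.98$.** Here $A$ has spectrum $\lambda$. Suppose $\|\Pi_0V\|\le2\varepsilon$. Cauchy–Binet gives $\sum_S\omega_S\ge1-4k\varepsilon^2\ge0.99$.

Applying Cauchy–Binet to minors of order $k-1$, as in volume sampling [19], gives
$$\sum_{S:\,\omega_S>0}\omega_S\|V_S^{-1}\|_F^2\le\sum_S\|\mathrm{adj}\,V_S\|_F^2\le k\ell .$$
Hence the sets with $\|V_S^{-1}\|\le10d$ have total weight at least $0.98$.

For each such set, $\|\Pi_0Z\|\le\beta:=20d\varepsilon$. So $Z$ is within angle $\arcsin\beta$ of the invariant subspace $\mathrm{range}(\Pi_S)$. This gives
$$Z^*HZ\succeq(1-\beta^2)(\theta+2\gamma)I,\qquad\|(I-ZZ^*)HZ\|\le2\beta .$$
Our bound on $\varepsilon$ ensures $\beta^2\le\gamma$ and $2\beta\le\alpha$. Therefore (A.1) holds and $f_S\ge\omega_S$, which proves (iii).

**Combining the subsets.** By (i), we can write
$$a_S(x)=\phi_S(x)\prod_{j\in S}\frac{\lambda_j-x}{\lambda_j-\theta}.$$
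Define
$$a(x)=\frac{\sum_S\phi_S(x)}{\sum_Sa_S(\theta)}\prod_{j\le k}\frac{\lambda_j-x}{\lambda_j-\theta}.$$
It has degree at most $2q+4k$, vanishes at $\lambda_1,\dots,\lambda_k$, and equals $1$ at $\theta$.

For $x\le\theta$, the ratio $(t-x)/(t-\theta)$ is nonincreasing in $t>\theta$. So the product over $[k]$ is at most the product over any $S$. At an eigenvalue $x\le\theta$, we have $a_S(x)\ge0$, and (ii) and (iii) give
$$|a(x)|\le\frac{\sum_Sa_S(x)}{\sum_Sa_S(\theta)}\le\frac1{0.99\cdot0.66\cdot0.98}<\frac85 .\qquad\square$$

## B Lemmas Needed for Proving Our Main Theorems

Fix $0\le\theta<\lambda_k$. Write $D=\deg_\theta$ and $\Delta_j=\lambda_j-\theta$.

### B.1 Reflecting the Roots

**Lemma B.1.** *There is a real polynomial $\psi$ of degree at most $D-k$, nondecreasing on $[\theta,\infty)$ and with $\psi(\theta)=1$, that has the following property. If $\Psi(x)=\psi(x)\prod_{j\le k}(1+(x-\theta)/\Delta_j)$, then every eigenvalue $x\le\theta$ satisfies*
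$$|\Psi(x)|\le|\psi(x)|\prod_{j\le k}\frac{\lambda_j-x}{\Delta_j}\le\frac85 .$$

*Proof.* Divide the polynomial of Definition 3.1 by $\prod_{j\le k}(\lambda_j-x)/\Delta_j$. The quotient has the form $\prod_y(x-y)/(\theta-y)$, over its complex roots $y$.

Replace each root with $\mathrm{Re}\,y>\theta$ by $2\theta-\bar y$. This keeps the polynomial real, preserves $|\theta-y|$, and does not increase $|x-y|$ for $x\le\theta$. Afterwards every $|x-y|$ is nondecreasing on $[\theta,\infty)$. The first inequality holds because $|\Delta_j+x-\theta|\le\lambda_j-x$. □

### B.2 Building Filters

**Lemma B.2.** *Let $\zeta,\xi\in(0,1/2]$ and $z\ge\lambda_k$. Let $J\subseteq[k]$ satisfy $|z-\lambda_j|\ge\zeta$ for $j\in J$. There is a real polynomial $P$ of degree $O(D\log(1/(\zeta\xi)))$ such that*

- *$P(z)=1$;*
- *$P(\lambda_j)=0$ for $j\in J$;*
- *$|P(\lambda_j)|\le\xi$ whenever $j>k$ and $\lambda_j\le(\theta+z)/2$.*

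*Proof.* For an integer $t$, define
$$P_t(x)=\frac{\psi(x)}{\psi(z)}\Big(\frac{\Psi(x)}{\Psi(z)}\Big)^t\prod_{j\in J}\frac{x-\lambda_j}{z-\lambda_j}. \tag{B.1}$$
Put $r_j=(z-\theta)/\Delta_j$ and $\Gamma=\prod_{j\le k}(1+r_j)$. Then $\Gamma\ge2$, since $r_k\ge1$. Let $x$ be an eigenvalue as in the third item.

If $x\le\theta$, then $|\Psi(x)/\Psi(z)|\le8/(5\Gamma)\le\Gamma^{-1/4}$. If $x>\theta$, then $x-\theta\le\Delta_j$ and $z-x\ge(z-\theta)/2$, so
$$\frac{\Delta_j+z-\theta}{\Delta_j+x-\theta}\ge1+\frac{r_j}4\ge(1+r_j)^{1/4}.$$
Since $\psi$ is nondecreasing, again $|\Psi(x)/\Psi(z)|\le\Gamma^{-1/4}$.

In both cases,
$$|P_0(x)|\le\frac85\prod_{j\in J}\frac{\Delta_j}{|z-\lambda_j|}.$$
For $x\le\theta$ this is Lemma B.1. For $x>\theta$ it follows from $|x-\lambda_j|\le\Delta_j$.

If $r_j\le1/2$, the $j$-th factor is $1/(1-r_j)\le(1+r_j)^2$. Otherwise it is at most $1/\zeta\le(1+r_j)^{t_0}$, where $t_0=2\log_2(1/\zeta)\ge2$. Hence $|P_t(x)|\le2\Gamma^{t_0-t/4}$. Take $t=\lceil4t_0+4\log_2(2/\xi)\rceil$. □

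**Lemma B.3** (moving the threshold). *If $z=\lambda_k-(\lambda_k-\theta)/256$, then $\deg_z=O(\deg_\theta)$.*

*Proof.* Use (B.1) with this $z$ and $J=[k]$. For $x\in[\theta,z]$, put $e_j=(z-x)/\Delta_j$. For $t\ge512$,
$$0\le P_t(x)\le\prod_j(1+256e_j)(1-e_j/2)^t\le1 .$$
For an eigenvalue $x\le\theta$, Lemma B.1 gives
$$|P_{512}(x)|\le(8/5)^{513}P_{512}(\theta)\le(8/5)^{513}.$$
Also $|\Psi(x)/\Psi(z)|\le1.6/1.9$, since $\Psi(z)\ge1+255/256$. For a large enough constant $t$, the polynomial $P_t$ therefore satisfies Definition 3.1 at $z$. □

### B.3 From Filters to Ritz Vectors

Let $\mathcal E$ be the event that $|u_i^*g|\ge w$ for all $i\le k$. Since $\Pr[|u_i^*g|\le t]\le t\sqrt d$, we have $\Pr[\mathcal E]\ge1-p$. On $\mathcal E$, the distinctness of $\lambda_1,\dots,\lambda_k>0$ implies $\dim\mathcal K_m\ge k$ and $\vartheta_k>0$ for $m\ge k$.

**Lemma B.4.** *Assume $\mathcal E$ and that $\lambda_1,\dots,\lambda_k$ are $\eta$-separated. Let $\nu\le1/2$ and $m\ge CD\log(d/(\eta\nu p))$, for an absolute constant $C$. Then $\mathcal K_m$ contains vectors $u_i+f_i+e_i$, for $i\le k$, such that*

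- *$\|(e_1,\dots,e_k)\|\le\nu$;*
- *$f_i\in\mathrm{span}\{u_j:j>k,\ \lambda_j>\theta\}$;*
- *$f_i=0$ if $\Delta_i\ge2\Delta_k$.*

*Proof.* Apply Lemma B.2 with $z=\lambda_i$, $J=[k]\setminus\{i\}$ and $\xi=w\nu/\sqrt k$. Take the vector $P(M)g/(u_i^*g)$. Let $e_i$ be its component on the eigenvalues covered by the third item of that lemma. □

The matrix with columns $u_i+f_i$ has least singular value at least $1$. So every unit vector in its range is within $\nu$ of a vector of $\mathcal K_m$, and this correspondence is linear.

**Lemma B.5.** *Suppose $\|(I-\Pi)(u_1,\dots,u_j)\|\le\nu\le1/2$, where $\Pi$ projects onto $\mathcal K_m$. Then every Ritz pair $(\vartheta,y)$ with $\vartheta\ge\lambda_{j+1}$ satisfies $\|My-\vartheta y\|\le2\nu$.*

*Proof.* Let $r=(M-\vartheta)y$, so $r\perp\mathcal K_m$. Write $y=y'+y''$ and $r=r'+r''$, splitting along $\mathrm{span}(u_1,\dots,u_j)$ and its complement. Then $\|r'\|\le\nu\|r\|$.

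On the complement, $0\preceq\vartheta I-M\preceq I$. Since $y^*r=0$,
$$\|r''\|^2\le-y''^*r''=y'^*r'\le\nu\|r\| .$$
Thus $\|r\|^2\le\nu^2\|r\|^2+\nu\|r\|$, which gives the claim. □

## C Proof Details for Our Main Theorems

We assume $\mathcal E$ throughout.

### C.1 Proof of Theorem 4.1

Termination is proved in Section C.2. Here we show that passing the tests is enough.

**Consequences of Tests 1 and 2.** For $j\le k$, we have $w|\chi(\lambda_j)|\le\|\chi(M)g\|$. By Test 2, each such $\lambda_j\ge b+\zeta$ is within $\zeta$ of one of $\vartheta_1,\dots,\vartheta_h$. The same holds if $j\le h$ and $\lambda_j<b+\zeta$, because then $b<\vartheta_j\le\lambda_j$.

Since $\eta>2\zeta$, this matches $\lambda_i$ to $\vartheta_i$ for each $i\le h$. No Ritz value is left for $\lambda_{h+1}$, so $\lambda_{h+1}<b+\zeta$. It follows that $c\ge\lambda_k/2$, and hence
$$\rho\ge\varepsilon,\qquad c\le\lambda_k\le\lambda_{h+1}<c+\rho/2. \tag{C.1}$$

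Each $\vartheta_i$ with $i\le h$ is at distance at least $\eta-\zeta$ from all eigenvalues other than $\lambda_i$. If $r\le\zeta$ bounds the residuals in Test 1, then for suitable phases of the $u_i$,
$$\|Y-(u_1,\dots,u_h)\|\le2\sqrt k\,r/\eta\le\varepsilon/50. \tag{C.2}$$

**Consequences of Test 3.** Let $\mathcal W=\mathrm{span}\{u_j:j>h,\ \lambda_j>c-\rho\}$. Since $|\pi|\ge1$ on $[0,c-\rho]$ and $Z\perp Y$, the component of $Z$ outside $\mathcal W$ has norm at most $\zeta+\varepsilon/50$.

Let $Z^\circ$ be the polar factor of the projection of $Z$ onto $\mathcal W$, and put $V^\circ=(u_1,\dots,u_h,Z^\circ)$. Then $\|V-V^\circ\|\le\varepsilon/10$. The deflated matrices $M_j^\circ$ of $V^\circ$ satisfy $\|M_j-M_j^\circ\|\le0.4\varepsilon$. All eigenvalues of $M$ on $\mathcal W$ lie in the interval $\mathcal I=(c-\rho,c+\rho/2)$.

(a) Since $h\le k-1$, we have $\|M_{k-1}\|\le c+\rho/2+0.4\varepsilon\le c+\rho$. Thus $(1-\delta)\|M_{k-1}\|\le c-\rho$, and $U^*V^\circ=0$.

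(b) The matrix $M_k^\circ$ keeps all eigenvalues of $M$ that are at most $c-\rho$. Apart from $k$ zeros, its other eigenvalues lie in $\mathcal I$, as do the corresponding $\lambda_{k+j}$. The endpoints of $\mathcal I$ have ratio at most $1+\delta$. Weyl's inequality gives the claim.

(c) Replacing $v_i$ by $v_i^\circ$ changes its Rayleigh quotient by at most $\varepsilon/5$. For $i\le h$, the new quotient equals $\lambda_i$. For $i>h$, both it and $\lambda_i$ lie in $\mathcal I$. The total error is at most $2\rho\le\delta\lambda_k$. □

### C.2 Proof of Theorem 4.2

Put $\tau=\delta\lambda_k/64$. By Lemma B.3, we may assume $\theta\ge\lambda_k-\tau$. Set $\nu=\zeta\eta\varepsilon^s/(40k)$, so that $\log(1/\nu)=O(L^2)$. We show that all tests pass once $m\ge C'DL^2$, for an absolute constant $C'$.

Take the vectors of Lemma B.4. Rayleigh quotients on $\mathrm{span}\{u_i+f_i\}$ are at least $\theta$. Hence $c\ge\theta-4\nu\ge\lambda_k-2\tau$, which gives
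$$\rho\ge15\tau,\qquad b>\lambda_k+\tau .$$
Call $i$ *high* if $\lambda_i\ge\lambda_k+\tau$. For high $i$, we have $f_i=0$.

**Test 1.** Apply Lemma B.5 to the high eigenvectors. Every Ritz pair above $b$ has residual at most $2\nu\le\zeta$.

**Test 2.** Let $z$ be as in the test. It is at distance at least $\zeta$ from all Ritz values. If $\dim\mathcal K_m<m$, then $\chi(M)g=0$ and we are done, so assume $\dim\mathcal K_m=m$.

Each high $\lambda_i$ is within $\nu$ of a Ritz value, and every other eigenvalue is below $b$. So $|z-\lambda_j|\ge\zeta/2$ for all $j\le k$. Also $\lambda_k\le(\theta+z)/2$. Lemma B.2 with $J=[k]$ gives a polynomial $P$ of degree less than $m$, with $P(z)=1$ and $\|P(M)g\|\le w\zeta/2$.

Let $R(x)=(\chi(x)-\chi(z)P(x))/(x-z)$ and $v=R(M)g\in\mathcal K_m$. Then
$$(M-z)v=\chi(M)g-\chi(z)P(M)g .$$
Projecting onto $\mathcal K_m$ gives $\zeta\|v\|\le|\chi(z)|w\zeta/2$. Projecting onto its complement gives $\|\chi(M)g\|\le\|v\|$. So the test passes.

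**Test 3.** Both (C.1) and (C.2) now hold, with $r=2\nu$. Let $x^\circ$ be a unit vector in $\mathrm{span}\{u_i+f_i:h<i\le k\}$. It is orthogonal to $u_1,\dots,u_h$ and is supported on eigenvalues in $[c-\rho/2,c+\rho/2]$.

Take the corresponding vector of $\mathcal K_m$ and project out $Y$. This gives $x\in\mathcal K_m\cap Y^\perp$, depending linearly on $x^\circ$, with
$$\|x-x^\circ\|\le\nu+4\sqrt k\,\nu/\eta\le\zeta\varepsilon^s/8 .$$
Since $\|\pi(M)\|\le\rho^{-s}\le\varepsilon^{-s}$,
$$\|\pi(M)x\|\le2^{-s}+\zeta/8\le\zeta\|x\| .$$
These vectors fill a subspace of dimension $k-h$, so the test passes.

**Implementation.** If the Lanczos recurrence terminates early, replace $m$ by $\dim\mathcal K_m\le d$. The recurrence gives the tridiagonal compression and $\|\chi(M)g\|$, using $m$ products and $O(md)$ further time.

Test 2 concerns at most $k$ intervals. On each of them $\log|\chi|$ is concave, and on the unbounded one it is increasing. It therefore suffices to check the endpoints.

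The space $\mathcal K_m\cap Y^\perp$ is the Krylov space of dimension $m-h$ started at $\prod_{i\le h}(M-\vartheta_i)g$. A second Lanczos run, of $O(m+s)$ steps, gives the compression of $\pi(M)^2$ to this space as a matrix of bandwidth $O(s)$. Its lowest $k-h$ eigenvectors take $\widetilde O(km^2)\le\widetilde O(kmd)$ time, and forming $V$ takes $O(kmd)$ time. Summing over the doubling rounds completes the proof. □

### C.3 Proofs of the Corollaries

*Proof of Corollary 4.3.* Run the competitor, compute $A^*V$ with $k$ more queries, and accept if $V^*MV\succ\lambda_{k+1}I$. Apply Theorem 3.2 to the list $(\lambda_1,\dots,\lambda_d,\lambda_{k+1})$.

The resulting polynomial vanishes at $\lambda_1,\dots,\lambda_k$, is at least $2/3$ at $\lambda_{k+1}$, and lies in $[0,1]$ at every eigenvalue. Thus $\deg_\theta\le2(q+k)$ for $\theta=\lambda_{k+1}$.

Use Lemma B.4 with $\nu=\varepsilon\eta/(8\sqrt k)$. All the $f_i$ vanish, so $\vartheta_k\ge\lambda_k-4\nu\ge\lambda_{k+1}+\eta/2$. By Lemma B.5, each of the top $k$ Ritz pairs has residual at most $2\nu$. Hence each $y_i$ has component at most $4\nu/\eta$ on $\mathrm{span}(u_{k+1},\dots,u_d)$. Summing the squares gives the claim. □

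*Proof of Corollary 4.4.* Combine Theorems 3.3, 4.1 and 4.2. □

*Proof of Corollary 4.5.* Cover $[0,1]$ by $O(1/\eta)$ overlapping intervals of length $2\eta$. By Lemma 2.3, the eigenvalues $\lambda'$ of $M'$ are $\eta$-separated with probability at least $1-O(\eta d^2/\sigma^2)\ge1-p$. Also $\|M'-M\|\le\sigma$, so Theorems 4.1 and 4.2 apply to $M'$.

Guarantees (b) and (c) pass to $M$ by Weyl's inequality. For (a), the thresholds $(1-\delta)\|M_{k-1}\|$ and $(1-\delta/2)\|M'_{k-1}\|$ differ by at least $\delta\lambda_k/2-\sigma\ge\varepsilon$. Lemma 2.2 then gives $\|U^*V\|\le\varepsilon/4+\sigma/\varepsilon\le\varepsilon$.

The first bound on the cost follows from Theorem 3.3 applied to $\lambda'$.

For the second bound, take $\theta=(1-\delta)\lambda'_k$. For each $j\le k$, let $T_j$ be a Chebyshev polynomial rescaled to $[0,\theta]$, so that $|T_j|\le1$ there and $T_j(\theta)=1$. A degree of $O\big(\log(2k)\sqrt{\lambda'_j/(\lambda'_j-\theta)}\big)$ ensures $T_j(\lambda'_j)\ge6k+1$. The polynomial
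$$a(x)=\prod_{j\le k}\frac{T_j(\lambda'_j)-T_j(x)}{T_j(\lambda'_j)-1}$$
vanishes at each $\lambda'_j$ and equals $1$ at $\theta$. On $[0,\theta]$ it is at most $(1+\frac1{3k})^k<8/5$ in absolute value. So it satisfies Definition 3.1. Finally, $1-\theta/\lambda'_j=\Omega(\delta+1-\lambda_k/\lambda_j)$, and Theorem 4.2 gives the stated sum. □
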